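\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathbf c}
\newcommand{\kk}{\mathbf k}
\newcommand{\pp}{\mathbf p}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\zz}{\mathsf z}
\newcommand{\ww}{\mathsf w}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
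\numberwithin{equation}{section}

\title{Arnold diffusion along finite-gap tori\\ for local perturbations of KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the actions of the periodic Korteweg--de Vries equation can
drift by an amount of order one under arbitrarily small local autonomous
Hamiltonian perturbations $\partial_xf'(u)$. The drifting solutions start
from finite-gap potentials. They follow, with any prescribed accuracy in
$H^s$, any regular curve of finite-gap tori with constant energy, constant
momentum and maximal crest height one. This holds for $f=\varepsilon g$, with
a single function $g\in C^\infty(\mathbb R)$ and every
$0<|\varepsilon|\le1$, and the drift takes time at most
$|\varepsilon|^{-2-o(1)}$. For a given curve and accuracy it also holds for
the polynomial densities $f=\pm u^K$ with $K$ large. The solutions make long
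flights near periodic KdV tori, separated by rare moments at which one crest
reaches the level where the perturbation acts. The infinitely many normal
modes are controlled by selecting the periods of the flights. This selection
rests on an exact identity for the Hessian of the KdV Hamiltonian.
\end{abstract}

\section{Introduction}\label{sec:intro}

The actions of an integrable system move slowly under a small Hamiltonian
perturbation, and normal forms bound this motion over long times. Arnold's
example \cite{Arnold} shows that the motion can still accumulate to a change
which does not tend to zero with the perturbation.

For the periodic Korteweg--de Vries (KdV) equation there are several results
of the first kind. Most finite-gap tori persist \cite{KP}, and the actions
are stable near finite-gap tori over long time intervals \cite{KM,Huang}.
This paper proves a result of the second kind. We change only the scalar
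nonlinearity of the equation, and we construct solutions whose actions travel
along prescribed curves of fixed length.

\subsection{KdV, finite-gap tori, and crest height}

Let $H^s_0$ be the Sobolev space of real functions of mean zero on
$\T=\R/\Z$. We study
\begin{equation}\label{eq:pde}
 u_t=-u_{xxx}-6uu_x+\partial_xf'(u)=\partial_x\nabla(H+F)(u),
\end{equation}
where
\[
 H=\int_\T\Bigl(\tfrac12u_x^2-u^3\Bigr)dx,\qquad
 F=\int_\T f(u)\,dx,\qquad P=\tfrac12\int_\T u^2\,dx .
\]
The energy $H+F$ and the momentum $P$ are conserved. For $f=0$, the function
$-u$ solves KdV in the normalization of \cite{KP,Huang}. In that case all the
actions $I=(I_n)_{n\ge1}$ are conserved, and $H$ and $P$ are functions of
them. We write $\mathcal T_I$ for the torus of potentials with actions $I$.
It is a \emph{finite-gap torus} if $I$ has finite support. Its \emph{crest
height} is
\[
 A(I)=\max\{u(x):u\in\mathcal T_I,\ x\in\T\}.
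\]

Let $S_0\subset\N$ be finite. We call $I\in(0,\infty)^{S_0}$ \emph{regular}
if the differentials of $H$, $P$ and $A$ on $(0,\infty)^{S_0}$ are independent
at $I$. An \emph{admissible curve of height $a_0$} is a smooth curve
$\gamma:[0,1]\to(0,\infty)^{S_0}$ of regular points along which $H$ and $P$
are constant and $A=a_0$. The regular points form an open dense set when
$|S_0|\ge3$; see Section~\ref{subsec:crest}. If $|S_0|\ge4$, each of them lies
on nonconstant admissible curves.

We say that $\gamma$ is \emph{$\delta$-shadowed in $H^s$ in time $T$} if
\eqref{eq:pde} has a solution $u\in C([0,T];H^s_0)$ with the following
properties.
\begin{itemize}
\item The initial datum is a finite-gap potential.
\item For some increasing homeomorphism $\chi:[0,T]\to[0,1]$,
\[
 \dist_{H^s}\bigl(u(t),\mathcal T_{\gamma(\chi(t))}\bigr)\le\delta
 \qquad(0\le t\le T).
\]
\item The solution passes within $H^s$ distance $\delta$ of every point of
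$\mathcal T_{\gamma(0)}$, and afterwards within distance $\delta$ of every
point of $\mathcal T_{\gamma(1)}$.
\end{itemize}

\subsection{Main diffusion result and consequences}

\begin{theorem}[Arnold diffusion for local perturbations]\label{thm:examples}
There are a function $g\in C^\infty(\R)$, vanishing on $(-\infty,1]$, and
integers $K_0(s)$ with the following property. Let $s\ge5$ be an integer, let
$\gamma$ be an admissible curve of height one, and let $\delta>0$. Then
$\gamma$ is $\delta$-shadowed in $H^s$ in each of these cases:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $f=\eps g$, for every $0<|\eps|\le1$, in time $T\le C|\eps|^{-2-\delta}$;
\item $f=\eps(u-1)_+^K$ with $K\ge K_0(s)$, for every $0<|\eps|\le1$, in time
$T\le C|\eps|^{-2-\delta}$;
\item $f=\eps(1-u)^{-K}$ with $K\ge K_0(s)$, for all sufficiently small
$\eps\ne0$;
\item $f=\pm u^K$, for all sufficiently large integers $K$, in a time
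polynomial in $K$.
\end{enumerate}
The constant $C$ does not depend on $\eps$. Along the solutions,
$\sup_t\|\partial_xf'(u(t))\|_{H^{s-1}}$ tends to zero as $\eps\to0$ in
\textup{(1)--(3)}, and as $K\to\infty$ in \textup{(4)}.
\end{theorem}

Existence of the solution on $[0,T]$ and the uniform bound on its $H^s$ norm
are part of the conclusion. All four cases follow from
Theorem~\ref{thm:main}, which treats admissible curves of any height and a
general class of densities.

In cases (1) and (2), every torus with $A\le1$ is invariant under
\eqref{eq:pde}. The theorem then gives two statements about a fixed equation.

\begin{corollary}[Instability and $L^2$ transitivity]\label{cor:trans}
Fix $s\ge5$, and fix $f$ as in Theorem~\ref{thm:examples}\textup{(1)} or
\textup{(2)}.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every regular finite-gap torus of height one is orbitally unstable in
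$H^s$.
\item There is $c>0$ with the following property. If $u_0,u_1\in H^1_0$ have
the same $L^2$ norm and $H^1$ norms at most $c$, then for every $\delta>0$
there are a solution $u$ and times $t_0<t_1$ with
$\|u(t_0)-u_0\|_{L^2}+\|u(t_1)-u_1\|_{L^2}<\delta$.
\end{enumerate}
\end{corollary}

The scope of these results is limited in three ways. The drift in $H^s$ takes
place at fixed crest height, that is, in a hypersurface of the
energy--momentum level. The densities must rise sharply near that height, so
we make no claim about generic densities, or about a fixed entire density as
$\eps\to0$. Finally, the exponents $K_0(s)$ produced by the proof are large.

\subsection{Relation to earlier work}

Our starting point is the paper of Huang \cite{Huang}. For analytic
perturbations of size $\eps$, he proves stability of the actions near every
compact family of finite-gap tori for times of order $\eps^{-1}$, assuming a
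higher Sobolev bound on the solution. Under stronger assumptions he reaches
times $\eps^{-1-\alpha}$ with $\alpha<1/10$. His geometric input is the
definiteness of the Hessian of the KdV Hamiltonian at finite-gap actions,
which builds on \cite{BK,KK,KMMT}. He uses it to confine the actions; here it
supplies the twist that steers them. We also use his explicit formula for
this Hessian. Our treatment of very high modes by division by cubic
differences is close to \cite[Section~3.2]{Huang}.

Kappeler and Montalto \cite{KM} consider smooth densities $\eps f(x,u)$, a
class that contains case (1) above. They prove stability for times of order
$\eps^{-2}$ near tori that satisfy Diophantine and Melnikov conditions, and
they suggest that instability results may be possible for such equations. Our
drift time exceeds their time scale by an arbitrarily small power. Our initial
tori need not satisfy their conditions, so this does not show that their
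theorem is optimal. For the Benjamin--Ono equation, Bambusi and G\'erard
\cite{BG} obtain exponentially long stability under analytic perturbations
with bounded vector field.

Results on instability in infinite dimension include Bourgain's work on
diffusion \cite{Bourgain}, the energy cascade for the two-dimensional
Schr\"odinger equation \cite{CKSTT}, the transverse instability of its
finite-gap tori \cite{GHHMP}, and Arnold diffusion in infinite lattices
\cite{GG}. We know of no earlier example of order-one drift along large
finite-gap tori for a local autonomous perturbation of KdV.

Several ideas come from finite dimension; see \cite{BKZ} for the general
problem there. Small localized perturbations that act once in a long period
appear in Herman's examples, as developed by Marco and Sauzin \cite{MS}.
Localized bumps are also used by Kaloshin, Levi and Saprykina \cite{KLS}. A
kick followed by a very long twist is an instance of the anti-integrable limit
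of Aubry and Abramovici \cite{AA}. The destabilizing effect of high dimension
is studied in \cite{BKal,CW}. Two further difficulties arise for
\eqref{eq:pde}. The perturbation is determined by one function of one real
variable, and every kick excites the closed gaps.

\subsection{Proof strategy and organization}

\paragraph{Rare encounters.}
We open the first $d$ gaps, with $d$ large. On a $d$-gap torus the maximal
height is approached only when all $d$ phases align. A density that acts only
near this height therefore produces a small kick at each alignment, and is
negligible in between. For large $d$, most orbits that are periodic up to
translation align once per period, even when the period is much longer than
the inverse of the kick. Over such a period, a tiny change of the actions
determines the next kick. We can therefore move the actions in any direction
tangent to the energy--momentum level.

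\paragraph{Selection of the periods.}
Each kick moves the normal modes by more than it moves the actions along the
curve, so the normal kicks must cancel. Their phases depend sensitively on the
earlier history and cannot be prescribed in advance. At each step, however,
many periods lead to the same tangential result. We show that the normal
phases are equidistributed to second order over these periods. We then select
a period for which the normal $H^s$ norm hardly increases.

\paragraph{Organization of the paper.}
Section~\ref{sec:setup} gives the coordinates and the general theorem.
Section~\ref{sec:return} estimates the return map, and
Section~\ref{sec:periods} constructs the sets of periods.
Section~\ref{sec:step} carries out the induction.
Section~\ref{sec:examples} proves Theorem~\ref{thm:examples} and
Corollary~\ref{cor:trans}. Appendix~\ref{sec:app} proves the transversality
estimate for the normal frequencies.

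\section{Coordinates, assumptions and the diffusion statement}\label{sec:setup}

\subsection{Birkhoff coordinates}

Put $j_n=2\pi n$. Let $\hh^s$ be the real Hilbert space of complex sequences
with
\[
 \|\zeta\|_s^2=\langle\zeta,\zeta\rangle_s
 =2\sum_{n\ge1}j_n^{2s+1}|\zeta_n|^2<\infty .
\]
The map $\mathcal Fu=(j_n^{-1/2}\hat u_n)_{n\ge1}$ satisfies
$\|\mathcal Fu\|_s=\|\partial_x^su\|_{L^2}$. We use the following facts.

\begin{enumerate}[label=(B\arabic*)]
\item There is a canonical map $\Phi$, with $\Phi(0)=0$ and
$d\Phi(0)=\mathcal F$, which is a real-analytic diffeomorphism
$H^s_0\to\hh^s$ for every integer $s\ge0$. The map $\Psi=\Phi-\mathcal F$ is
analytic from $H^s_0$ to $\hh^{s+1}$ \cite[Theorems~1.3 and~1.4]{KST}.
Consequently $\Phi^{-1}-\mathcal F^{-1}$ is analytic from $\hh^s$ to
$H^{s+1}_0$. Our $\Phi(u)$ is $-2^{-1/2}$ times the positive-index part of
the map of \cite{KST}, evaluated at $-u$.
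\item Write $\zeta=\Phi(u)$ and $\zeta_n=\sqrt{I_n}\,e^{\ii\theta_n}$. Then
$P=j\cdot I$ and $H=\sum j_n^3I_n-V(I)$, where $V$ is analytic on a
neighborhood of the positive cone of $\ell^2$ \cite{KP,KMMT}. The KdV flow
adds $t\omega_n$ to $\theta_n$, where $\omega_n=j_n^3-\partial_{I_n}V$.
Translation by $x$ adds $j_nx$ to $\theta_n$.
\item $D^2V$ is positive definite at every finite-gap action
\cite[Theorem~A.1]{Huang}.
\end{enumerate}
Action vectors are measured in the norm $\|I\|=\sum n^3|I_n|$.

\subsection{The crest}\label{subsec:crest}

For a finite set $S$ and $I\in(0,\infty)^S$, put
$W(\theta)=\Phi^{-1}(\sqrt I\,e^{\ii\theta})(0)$. The potential with angles
$\theta$ is then $u(x)=W(\theta+jx)$.

\begin{lemma}[Unique nondegenerate crest]\label{lem:crest}
The function $W$ is even. It attains its maximum $A(I)$ only at $\theta=0$,
and $D^2W(0)$ is negative definite. Moreover $\min W>-A(I)$.
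\end{lemma}

\begin{proof}
We use the standard description of the isospectral set of $-\partial_x^2-u$
\cite{PT,KP}. Let $\lambda_n$ be its band edges, $\mathsf D$ its
discriminant, $\mu_n$ its Dirichlet eigenvalues and $\varkappa_n$ the
corresponding Floquet exponents. The map
$u\mapsto(\mu_n,\varkappa_n)_{n\in S}$ is a diffeomorphism of $\mathcal T_I$
onto the product of the circles
\[
 (-1)^n\mathsf D(\mu_n)=2\cosh\varkappa_n,\qquad
 \lambda_{2n-1}\le\mu_n\le\lambda_{2n}.
\]
The trace formula reads
\[
 u(0)=-\lambda_0+\sum_{n\in S}(2\mu_n-\lambda_{2n-1}-\lambda_{2n}).
\]
So the maximum is attained only where $\mu_n=\lambda_{2n}$ for all $n$. Since
$\mathsf D'(\lambda_{2n})\ne0$, the $\varkappa_n$ are coordinates near this
point and $\lambda_{2n}-\mu_n\asymp\varkappa_n^2$. Hence the maximum is
nondegenerate. Also $\max W+\min W=-2\lambda_0$, which is positive because
$u\ne0$ has mean zero.

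The angles of \cite{KP} are sums of integrals of normalized differentials
from the points $\lambda_{2m-1}$ to the Dirichlet points. They all equal $\pi$
at the maximum, which gives $\theta=0$ in our normalization. The reflection
$x\mapsto-x$ fixes each $\mu_n$ and reverses each $\varkappa_n$, so it
reverses the angles. It also fixes $u(0)$, so $W$ is even.
\end{proof}

By Lemma~\ref{lem:crest} and (B1),
\begin{equation}\label{eq:height}
 A(I)=2\sum_n\sqrt{j_nI_n}+A_1(\sqrt I),
\end{equation}
where $A_1$ is analytic on $\hh^0$ and vanishes to second order at the origin.
Along a ray $tI^0$, as $t\downarrow0$, the directions of $dH$, $dP$ and $dA$
tend to $(j_n^3)$, $(j_n)$ and $(\sqrt{j_n/I^0_n})$. If $|S|\ge3$, these
vectors are independent for suitable $I^0$. By analyticity the regular points
are open and dense in $(0,\infty)^S$.

\subsection{Hypotheses on the density and the main theorem}

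Fix an integer $s\ge5$ and put
\[
 k=s+50,\qquad r_0=60\,k\,(s+126).
\]
The following hypothesis describes a density that rises from a negligible
size to the size $\kappa$ across a layer of width $h$.

\begin{assumption}[An $(h,\kappa)$-wall at height $a_0$]\label{ass:wall}
For some $a$ with $|a-a_0|\le h$:
\begin{enumerate}[label=(W\arabic*)]
\item $\|f\|_{C^k([-a_0+h,\,a+h^2])}\le\kappa h^{-2k}$;
\item $\|f\|_{C^k([-a_0+h,\,a-h])}\le\kappa^{20}$;
\item $f$ or $-f$ is nondecreasing and convex on $[a-h,a+h^2]$, and
$|f(a-h^2)|\ge\kappa$.
\end{enumerate}
\end{assumption}

\begin{theorem}[Diffusion along a wall]\label{thm:main}
Let $\gamma$ be an admissible curve of height $a_0$, let $r\ge r_0$, and let
$\delta>0$. There is $h_0>0$ with the following property. Suppose that
$h\le h_0$, that $h^r\le\kappa\le h^{r_0}$, and that $f$ satisfies
Assumption~\ref{ass:wall}. Then $\gamma$ is $\delta$-shadowed in $H^s$ in time
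$T\le\kappa^{-2}h^{-r_0}$, by a solution with values in $[-a_0+h,a+h^2]$.
\end{theorem}

\subsection{Preliminary reductions and scales}\label{subsec:scales}

Choose an integer $d\ge\max(20r,\max S_0)$ so large that
$\bar\omega:=\omega_d-d\omega_1$ is positive on $\gamma$. This is possible by
(B2). Put $S=\{1,\dots,d\}$ and $D=d-2$. Give the actions in $S\setminus S_0$
a common small positive value, and correct the other actions by the implicit
function theorem so that $H$, $P$ and $A$ keep their values. The new curve is
admissible and arbitrarily close to $\gamma$. We may therefore assume that
$\gamma$ lies in $(0,\infty)^S$.

Fix a small compact neighborhood $\mathscr N\subset(0,\infty)^S$ of $\gamma$.
From now on, constants may depend on $s,r,\delta,d,\gamma,\mathscr N$, but not
on $h$, $\kappa$ or $f$, and $h$ is always sufficiently small.

We write $z=(\zeta_n)_{n>d}$ and $J=(I_n)_{n>d}$ for the normal variables, and
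$I_\circ=(I_2,\dots,I_{d-1})$. Define
\begin{equation}\label{eq:rotation}
 \Omega_n=\frac{\omega_n-n\omega_1}{\bar\omega},\qquad
 v=(\Omega_2,\dots,\Omega_{d-1})\in\R^D,\qquad \cc=(H,P,J).
\end{equation}
Thus $\Omega_1=0$ and $\Omega_d=1$. Each derivative of $\Omega_n$ of fixed
order is $O(n^3)$.

Both $(I_\circ,\cc)$ and $(v,\cc)$ are analytic coordinates on a ball of fixed
radius around each point of $\mathscr N$, in the norm $\|\cdot\|$. For the
first system this follows from $\bar\omega\ne0$. For the second, suppose that
$e\in\R^S$ is annihilated by $dv$, $dH$ and $dP$. Then $e$ is orthogonal to
$\omega$ and $j$, while $d\omega_S[e]$ lies in the span of $\omega_S$ and
$j_S$. Hence $D^2V[e,e]=0$, and $e=0$ by (B3).

We use the scales
\begin{equation}\label{eq:scales}
\begin{gathered}
 \rho=h^{1/3},\quad \Lambda=h^{-2k},\quad \mu=\Lambda\kappa,\quad
 \nu=\kappa^{20},\quad w=\Lambda^{-2},\quad \sigma=\kappa\Lambda^{-3},\\
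 N=\Lambda^{10},\quad R=N^{32},\quad \eta=N^{-42},\quad
 \varpi=\eta^3N^{-s},\quad Q=\kappa^{-1}\varpi^{-2},
\end{gathered}
\end{equation}
where $1/\sigma$, $N$ and $Q$ are rounded up to integers. Here $\mu$ bounds a
kick, $\sigma$ is the step along the curve, and $Q$ is the length of a flight.
The normal modes will stay of size $\eta$, and $N$ is a cutoff for their
indices. Since $\kappa\le h^{r_0}\le C\varpi^3$,
\begin{equation}\label{eq:ineq}
 \mu\le\varpi^2,\qquad Q\le\kappa^{-2}\le h^{-2r},\qquad \nu\le Q^{-10}.
\end{equation}

Finally, we extend $f$ from $[-a_0+h,a+h^2]$ to $\R$ with
$\|f\|_{C^k(\R)}\le C\mu$. Our solutions will not leave this interval. By the
classical energy method, data in $H^{s+3}_0$ have unique solutions in that
space, and these continue as long as their $H^s$ norm is bounded.

\section{The return map and a single encounter}\label{sec:return}

When two points are compared, $\Delta$ denotes the difference of the values of
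a quantity at those points.

\subsection{The perturbation in Birkhoff coordinates}

Equation \eqref{eq:pde} reads $\dot\zeta_n=\ii\omega_n\zeta_n+X_n$, where
$X=d\Phi(u)[\partial_xf'(u)]$. Put
\[
 \mathcal A_n=2\operatorname{Re}(\bar\zeta_nX_n)=-\partial_{\theta_n}F,\qquad
 \mathcal D=-2\sum_{n>d}j_n^{2s+1}\partial_{\theta_n},\qquad
 \Gamma=2\langle z,X\rangle_s=\mathcal DF .
\]
Then $\dot I=\mathcal A$ and $\frac d{dt}\|z\|_s^2=\Gamma$. The field $X$
loses one derivative, but $\Gamma$ does not.

\begin{lemma}[Energy estimates]\label{lem:field}
Consider points in a fixed small $\hh^s$ neighborhood of the tori over
$\mathscr N$. Suppose that $\|f\|_{C^k}\le\mm$ on an interval containing the
values of the corresponding potentials. Then
\begin{gather}
 \|X\|_{s-1}+|\Gamma|\le C\mm,\label{eq:X0}\\
 \|\Delta X\|_0+\|\Delta\mathcal A\|\le C\mm\|\Delta\zeta\|_1,\qquad
 |\langle\Delta\zeta,\Delta X\rangle_1|\le C\mm\|\Delta\zeta\|_1^2.
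 \label{eq:X1}
\end{gather}
Near these tori, $F$ has $C^3$ norm $O(\mu)$ on $\hh^1$, and $\Gamma$ extends
to a function with $C^3$ norm $O(\mu)$ on $\hh^s$. If $z=0$, then
$\|X\|_{s+43}\le C\mu$.
\end{lemma}

\begin{proof}
The derivatives of the maps in (B1) are bounded near compact sets. This gives
the bounds on $X$, $\Delta X$ and $F$. The bound on $\Delta\mathcal A$ follows
from
\begin{equation}\label{eq:A}
 \|\Delta\mathcal A\|\le C\bigl(\|\Delta\zeta\|_1\|X\|_1
 +\|\zeta\|_2\|\Delta X\|_0\bigr).
\end{equation}

Next write
\[
 X=\mathcal F\partial_xf'(u)+X^\flat,\qquad
 X^\flat=d\Psi(u)[\partial_xf'(u)].
\]
By (B1) at the levels $0$ and $s-1$, the field $X^\flat$ is $C^3$ from $\hh^1$
to $\hh^1$ and from $\hh^s$ to $\hh^s$, with the required bounds. It remains
to treat the first term of $X$.

We have $\Delta\zeta=\mathcal F\Delta u+\Delta\Psi$ with
$\|\Delta\Psi\|_2\le C\|\Delta\zeta\|_1$. The contribution of $\Delta\Psi$ to
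the pairing in \eqref{eq:X1} is bounded by means of
$|\langle\cdot,\cdot\rangle_1|\le\|\cdot\|_2\|\cdot\|_0$. Also
$\Delta f'(u)=b\,\Delta u$ with $\|b\|_{C^2}\le C\mm$, and
\[
 \int\Delta u_x\,\partial_x^2(b\,\Delta u)\,dx
 =\int\Bigl(\tfrac32b_x(\Delta u_x)^2+b_{xx}\Delta u\,\Delta u_x\Bigr)dx .
\]
This proves \eqref{eq:X1}.

For $\Gamma$, put $u_\perp=\mathcal F^{-1}z$. By (B1), $u-u_\perp$ is an
analytic function of $\zeta\in\hh^s$ with values in $H^{s+1}$. Hence the only
term of $\Gamma$ that can lose a derivative is, with $b=f''(u)$,
\[
 2\int\partial_x^su_\perp\,\partial_x^s(b\,\partial_xu_\perp)\,dx
 =\int\Bigl(2\,\partial_x^su_\perp\,[\partial_x^s,b]\partial_xu_\perp
 -b_x(\partial_x^su_\perp)^2\Bigr)dx .
\]
The right side is a bounded trilinear form of
$(b,u_\perp,u_\perp)\in(H^s)^3$. This gives both assertions about $\Gamma$.
\end{proof}

\subsection{Passes}

The angle $\phi=\theta_d-d\theta_1$ is invariant under translations, and
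$\dot\phi=\bar\omega+O(\mu)>0$. A \emph{pass} is a piece of trajectory on
which $\phi$ increases from $-\pi$ to $\pi$. On a pass we use the variables
\[
 \xi_n=e^{-\ii(n\theta_1+\Omega_n(I)\phi)}\zeta_n .
\]
They are invariant under translations and under the KdV flow, and
$\xi_1,\xi_d>0$. Up to a translation,
\[
 \zeta=\RR_\phi\xi:=\bigl(e^{\ii\Omega_n(I)\phi}\xi_n\bigr)_{n\ge1}.
\]
We identify $\xi$ with $(y,I_S,z)$. Here $y\in(\R/2\pi\Z)^D$ lists the
arguments of $\xi_2,\dots,\xi_{d-1}$, and $z$ now denotes $(\xi_n)_{n>d}$. We
put $y_1=y_d=0$.

Differentiation gives
\begin{equation}\label{eq:ode}
 \frac{d\xi_n}{d\phi}
 =\tau\bigl(e^{-\ii\Omega_n\phi}X_n-\ii b_n\xi_n\bigr),\qquad
 \frac{dI}{d\phi}=\tau\mathcal A ,
\end{equation}
where
\[
 \tau=\frac1{\bar\omega+d\phi[X]},\qquad
 b_n=n\,d\theta_1[X]+\Omega_n\,d\phi[X]+\phi\,d\Omega_n[X]\in\R .
\]
By translation invariance, all terms can be evaluated at $\RR_\phi\xi$. Let
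$\xi(\phi)$ be the solution with $\xi(-\pi)=\xi$, and put $\xi^+=\xi(\pi)$.
The next pass starts from $\RR_{2\pi}\xi^+$. The map $\RR_{2\pi}$ fixes the
actions and adds $2\pi v$ to $y$.

Put $\mathscr N_a=\{I\in\mathscr N:|A(I)-a|\le h^2/2\}$. Let $\mathcal U$ be
the set of $\xi\in\hh^{s+3}$ with $\xi_1,\xi_d>0$ and
$\dist(I_S,\mathscr N_a)+\|z\|_s\le3\eta$. We call $\xi\in\mathcal U$
\emph{quiet} if $\dist(y,2\pi\Z^D)\ge\rho$.

\begin{lemma}[Estimates for one pass]\label{lem:pass}
The pass starting at $\xi\in\mathcal U$ exists, and $-a_0+h\le u\le a+h^2$
along it. Put $\mm=\nu$ for quiet points and $\mm=\mu$ in general. Then
\begin{gather}
 \|\xi(\phi)-\xi\|_2+\|I(\phi)-I\|
 +\bigl|\|z(\phi)\|_s^2-\|z\|_s^2\bigr|\le C\mm,\label{eq:p0}\\
 P^+=P,\qquad |H^+-H|\le C\nu,\qquad \|\cc^+-\cc\|\le C\mu\eta.\label{eq:p1}
\end{gather}
For two nearby points of $\mathcal U$, with $\mm=\nu$ if both are quiet,
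\begin{gather}
 |\Delta y(\phi)-\Delta y|+\|\Delta I(\phi)-\Delta I\|
 \le C\mm\|\Delta\xi\|_1,\label{eq:p2}\\
 \|\Delta z(\phi)\|_1\le\|\Delta z\|_1+C\sqrt\mm\,\|\Delta\xi\|_1,
 \label{eq:p3}\\
 \|\Delta\cc^+-\Delta\cc\|\le C\mm\bigl(\|\Delta z\|_1
 +\eta\|\Delta\xi\|_1\bigr)+C\nu\|\Delta\xi\|_1.\label{eq:p4}
\end{gather}
\end{lemma}

\begin{proof}
We have $|b_n|\le C\mm n^3$ and $s\ge5$. So \eqref{eq:X0} and \eqref{eq:ode}
give existence and \eqref{eq:p0} with $\mm=\mu$. In particular
$\|z\|_s\le4\eta$ on the pass, and $u(x)=W(\theta+jx)+O(\eta)$.
Lemma~\ref{lem:crest} gives the stated range of $u$.

If $u(x)>a-h$ at some point, then $\theta+jx=O(\sqrt h)$ modulo $2\pi$, again
by Lemma~\ref{lem:crest}. This forces $\phi=O(\sqrt h)$ and $y=O(\sqrt h)$.
Hence $u\le a-h$ throughout a quiet pass, and at both ends of any pass. Now
(W2) gives \eqref{eq:p0} with $\mm=\nu$ for quiet points.

Conservation of $H+F$ expresses $H^+-H$ as the difference of the values of $F$
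at the two ends of the pass, so it is $O(\nu)$. The normal part of
$\mathcal A$ has norm at most $C\|z\|_1\|X\|_1$. This proves \eqref{eq:p1}.

For differences, put $\zeta=\RR_\phi\xi$ at a fixed value of $\phi$. Then
\[
 \|\Delta\zeta-e^{\ii\Omega\phi}\Delta\xi\|_2+|\Delta\tau|\le C\|\Delta\xi\|_1,
 \qquad |\Delta(\tau b_n)|\le C\mm n^3\|\Delta\xi\|_1 .
\]
Take the $\hh^1$ product of $\Delta\xi$ with the difference of the two
equations \eqref{eq:ode}. The term $\ii\tau b\,\Delta\xi$ contributes zero,
since $b_n$ is real. The terms in which $\Delta$ falls on $\tau b_n$ or on
$\tau e^{-\ii\Omega_n\phi}$ are $O(\mm\|\Delta\xi\|_1^2)$, because
$\|\xi\|_4\le C$ and $\|X\|_4\le C\mm$. The remaining term is
$\tau\langle e^{\ii\Omega\phi}\Delta\xi,\Delta X\rangle_1$, and it obeys the
same bound by \eqref{eq:X1}. Thus
\[
 \bigl|\|\Delta\xi(\phi)\|_1^2-\|\Delta\xi\|_1^2\bigr|\le C\mm\|\Delta\xi\|_1^2 .
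\]
The equations for $I$ and for the first $d$ components have Lipschitz constant
$O(\mm)$. This gives \eqref{eq:p2}. Subtracting these components in the last
display gives \eqref{eq:p3}.

Finally, apply \eqref{eq:A} to the normal components only, and use
\eqref{eq:p3} with $\sqrt\mm\le\eta$. This bounds the $J$ part of
\eqref{eq:p4}. The $H$ part comes from the values of $F$ at the ends of the
pass, where $F$ has Lipschitz constant $O(\nu)$.
\end{proof}

\subsection{Encounters}

An \emph{encounter} is a pass with $|y|\le w$. Fix the action vector $I^*$ of
a point of $\mathcal U$, and mark quantities evaluated at $I^*$ by a star.
Define $\zeta^*(\phi,y,z)$ by
\[
 \zeta^*_n=\sqrt{I_n^*}\,e^{\ii(y_n+\Omega_n^*\phi)}\quad(n\le d),\qquad
 \zeta_n^*=e^{\ii\Omega_n^*\phi}z_n\quad(n>d),
\]
and put
\[
 \MM(y,z)=\frac1{\bar\omega^*}\int_{-\pi}^\pi F(\zeta^*)\,d\phi,\qquad
 G(y,z)=\frac1{\bar\omega^*}\int_{-\pi}^\pi\Gamma(\zeta^*)\,d\phi .
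\]
These functions have $C^3$ norms $O(\mu)$, for $z$ near zero in $\hh^1$ and
$\hh^s$ respectively. For finitely supported $z$ we have $G=\mathcal D\MM$.

\begin{lemma}[Nondegeneracy of the kick]\label{lem:melnikov}
We have $\MM_y(0,0)=0$. For $|y|\le w$, the matrix $\MM_{yy}(y,0)$ is definite,
and its eigenvalues have modulus at least $c\kappa$.
\end{lemma}

\begin{proof}
We have
\[
 \bar\omega^*\MM(y,0)=\int_{-\pi}^\pi\int_\T
 f\bigl(W(y+\Omega^*\phi+jx)\bigr)\,dx\,d\phi .
\]
This is even in $y$, because $W$ is even. Since $\mu w=\kappa/\Lambda$, it
suffices to bound the Hessian at $y=0$. We may assume that $f$ itself is
nondecreasing and convex in (W3).

Let $y'$ be the projection of $y$ onto the orthogonal complement of
$\operatorname{span}(\Omega^*_S,j_S)$ in $\R^S$, for the scalar product
$-D^2W(0)$. Then $|y'|\asymp|y|$. Replacing $y$ by $y'$ only shifts the
variables of integration, and $W\le a-h$ near $\phi=\pm\pi$. Hence
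\[
 \bar\omega^*\MM_{yy}(0,0)[y,y]=\iint_{W>a-h}
 \Bigl(f'(W)D^2W[y',y']+f''(W)(DW\cdot y')^2\Bigr)dx\,d\phi+O(\nu|y|^2).
\]

The domain of integration is a small neighborhood of $(\phi,x)=0$. On it we
have $A-W\asymp\phi^2+x^2$ and $D^2W[y',y']\le-c|y|^2$. By the choice of $y'$,
we also have $|DW\cdot y'|\le C(A-W)|y|$. By the Morse lemma in two variables,
the image of $dx\,d\phi$ under $W$ has density comparable to one on $[a-h,A]$.
The integral is therefore at most
\[
 |y|^2\Bigl(-c\int_{a-h}^Af'(u)\,du+C\int_{a-h}^Af''(u)(A-u)^2\,du\Bigr).
\]
Integration by parts bounds the second integral by $4h$ times the first. The
first is at least $\kappa-\nu$, by (W2), (W3) and $|A-a|\le h^2$.
\end{proof}

Let $\Pi$ be the projection onto the normal indices $n\le N$.

\begin{lemma}[Expansion of an encounter]\label{lem:encounter}
Let $\xi\in\mathcal U$ satisfy $|y|\le w$ and $\|I-I^*\|\le\varpi$. Then
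\begin{gather}
 |I_\circ^+-I_\circ+\MM_y(y,\Pi z)|
 +\sum_{n>d}n^3|I_n^+-I_n+\partial_{\theta_n}\MM(y,\Pi z)|
 \le C\mu\eta/N,\label{eq:e1}\\
 \|z^+\|_s^2-\|z\|_s^2=G(y,\Pi z)+O(\mu\eta^2N^{-1/2}).\label{eq:e2}
\end{gather}
For two such points,
\begin{equation}\label{eq:e3}
 |\Delta I_\circ^+-\Delta I_\circ+\MM_{yy}(0,0)\Delta y|
 \le C\mu\bigl(w\|\Delta\xi\|_1+\|\Delta I\|+\|\Delta z\|_1\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:p0},
\begin{equation}\label{eq:frozen}
 \|\RR_\phi\xi(\phi)-\zeta^*(\phi,y,z)\|_1+|\tau-1/\bar\omega^*|\le C\varpi .
\end{equation}
Also $\|z-\Pi z\|_1\le C\eta N^{-4}$. Integrating $dI/d\phi=\tau\mathcal A$
and using \eqref{eq:X1} gives \eqref{eq:e1}.

For \eqref{eq:e3}, take the difference of the integrals
$-\int\tau\,\partial_{\theta_n}F\,d\phi$, $2\le n<d$. By \eqref{eq:p2} and
\eqref{eq:p3}, the tangential angles differ by $\Delta y$ plus a multiple of
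the bracket in \eqref{eq:e3}. The other arguments of $F$, and $\tau$, differ
by a multiple of that bracket. The second derivatives of $F$ are within
$O(\mu w)$ of their values at $\zeta^*(\phi,0,0)$. This proves \eqref{eq:e3}.

For \eqref{eq:e2} we work with the time $t$ and the coordinates
$\zeta=(\zeta_S,z)$. The pass has bounded duration. For $n>d$ put
$x_n=j_n^{s+1/2}\zeta_n$ and $x_{-n}=\bar x_n$. Taylor expansion in $z$ gives
\[
 \Gamma(\zeta_S,z)-\Gamma(\zeta_S,\Pi z)
 =2\langle z-\Pi z,X(\zeta_S,0)\rangle_s
 +\sum_{\max(|n|,|m|)>N}\Gamma_{nm}(\zeta_S)x_nx_m+O(\mu\eta^3).
\]
The linear term is $O(\mu\eta N^{-43})=O(\mu\eta^2/N)$. The coefficients
$\Gamma_{nm}$ are symmetric, and they and their time derivatives are $O(\mu)$.
Moreover $\Gamma_{n,-n}=0$, since $\Gamma=\mathcal DF$ has mean zero with
respect to the normal angles.

We have $\dot x_n=\ii(2\pi n)^3x_n+n\,r_n$ with $\|r\|_{\ell^2}\le C\eta$.
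Integrate each quadratic term by parts in time, dividing by $n^3+m^3$. By
Cauchy--Schwarz, the time integral of the quadratic sum is at most
\[
 C\mu\eta^2\Biggl(\sum_{\substack{\max(|n|,|m|)>N\\ n+m\ne0}}
 \frac{\max(n^2,m^2)}{(n^3+m^3)^2}\Biggr)^{1/2}\le C\mu\eta^2N^{-1/2},
\]
because $|n^3+m^3|\ge\frac34|n+m|\max(n^2,m^2)$. Finally, translation
invariance and \eqref{eq:frozen} give
\[
 \int\Gamma(\zeta_S,\Pi z)\,dt=G(y,\Pi z)+O(\mu N^s\varpi),
\]
and $N^s\varpi=\eta^3$.
\end{proof}

\section{Resonances and the choice of periods}\label{sec:periods}

A lattice point $\pp=(p,q)\in\Z^D\times\N$ represents a flight of $q$ passes
with $v$ close to $p/q$. During this flight the $n$-th normal mode makes
$q\Omega_n$ turns. The gradient of $q\,\Omega_n(p/q,\cc)$ with respect to
$\pp$ is
\[
 \kk_n(I)=\bigl(\partial_v\Omega_n,\ \Omega_n-v\cdot\partial_v\Omega_n\bigr)
 \in\R^{D+1},
\]
where derivatives are taken at fixed $\cc$. Let $\mathcal L$ be the set of
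integer vectors $\ell$ supported in $(d,N]$ with $1\le|\ell|_1\le2$. For
$\ell\in\mathcal L$ put $\kk_\ell=\sum\ell_n\kk_n$. This function has $C^1$
norm $O(N^3)$.

\begin{proposition}[Sets of good periods]\label{prop:periods}
Fix $M_0\in\N$ and $\delta'>0$. For small $h$ there is a curve $\gamma_*$ in
$\mathscr N_a$, with $|\gamma_*-\gamma|\le\delta'$ and $|\dot\gamma_*|\le C$,
along which $H$ and $P$ are constant, and such that
\begin{equation}\label{eq:ends}
 |m\cdot\omega_S(\gamma_*(t))|\ge h^3
 \qquad(t\in\{0,1\},\ m\in\Z^S,\ 0<|m|\le M_0).
\end{equation}
Put $I^i=\gamma_*(i\sigma)$ and $v^i=v(I^i)$. For each $0\le i<1/\sigma$ there
is a nonempty set $\mathcal P_i$ of lattice points with
$|\pp-Q(v^i,1)|\le CR$ such that
\begin{gather}
 \dist(lp/q,\Z^D)>\rho\qquad(\pp\in\mathcal P_i,\ 0<l<q),\label{eq:noreturn}\\
 \Bigl|\sum_{\pp\in\mathcal P_i}e^{2\pi\ii\,\kk_\ell(I^i)\cdot\pp}\Bigr|
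 \le CN^{-5}|\mathcal P_i|\qquad(\ell\in\mathcal L).\label{eq:weyl}
\end{gather}
\end{proposition}

\begin{proof}
\emph{A random curve.}
Choose linear maps $L_t:\R^S\to\R^{d-3}$, smooth in $t$, such that
$\Theta_t=(H,P,A,L_t)$ is a local diffeomorphism at $\gamma(t)$. For
$\mathsf b$ in a fixed small cube around $0\in\R^d$, define $\gamma_*$ by
\[
 \Theta_t(\gamma_*(t))=\Theta_t(\gamma(t))+\mathsf b .
\]
Choose $\mathsf b$ uniformly in the part of the cube where
$|a_0+\mathsf b_3-a|\le h^2/2$. For each $t$, the laws of $\gamma_*(t)$ and of
$v(\gamma_*(t))$ have densities at most $Ch^{-2}$. We show that three
conditions hold with probability $1-o(1)$.

The first is \eqref{eq:ends}. By (B3), the gradient of $m\cdot\omega_S$ does
not vanish, so \eqref{eq:ends} fails with probability $O(h)$.

\emph{Normal resonances.}
Put $\beta=N^{-26}$. The second condition is
\begin{equation}\label{eq:nonres}
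 \dist\bigl(m\kk_\ell(\gamma_*(t)),\Z^{D+1}\bigr)\ge\beta
 \qquad(0\le t\le1,\ 1\le m\le N,\ \ell\in\mathcal L).
\end{equation}
For $\mathbf n\in\Z^{D+1}$ consider the function
\[
 \psi=(m\kk_\ell-\mathbf n)\cdot(v,1)=m\,\ell\cdot\Omega-\mathbf n\cdot(v,1).
\]
Since $\cc$ is constant along $\gamma_*$, the derivative of $\psi$ along the
curve is $(m\kk_\ell-\mathbf n)\cdot(\dot v,0)$.

Suppose that $|m\kk_\ell-\mathbf n|<\beta$ at $\gamma_*(t_0)$. For
$|t-t_0|\le\sqrt\beta$ we then have
$|m\kk_\ell-\mathbf n|\le CN^4\sqrt\beta\le1$, and hence $|\psi|\le N^5\beta$.
So the curve spends a time at least $\sqrt\beta$ in the set
\[
 \mathcal Z=\bigcup_{\ell,m,\mathbf n}
 \{I\in\mathscr N:|m\kk_\ell-\mathbf n|\le1,\ |\psi|\le N^5\beta\}.
\]

To estimate its measure, cover $\mathscr N$ by a grid of cubes of side
$N^{-4}$. For each cube and each pair $(\ell,m)$, only $O(1)$ vectors
$\mathbf n$ occur. By \eqref{eq:rotation}, we have
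$\bar\omega\psi/m=\ww\cdot\omega$ for a constant real vector $\ww$ with normal
part $\ell$, with $\ww\cdot j=0$, and with $|\ww|\le CN^3$. If the cube meets
the set labelled by $(\ell,m,\mathbf n)$, Lemma~\ref{lem:trans} gives
$|\nabla(\ww\cdot\omega)|\ge c$ at one point of the cube. This gradient varies
by $O(1/N)$ on the cube. So the set occupies a fraction at most $CN^9\beta$ of
the cube.

There are $O(N^3)$ pairs $(\ell,m)$, whence $|\mathcal Z|\le CN^{12}\beta$. By
Fubini's theorem and Markov's inequality, \eqref{eq:nonres} fails with
probability at most $Ch^{-2}N^{12}\sqrt\beta=Ch^{-2}/N$.

\emph{Early returns.}
Call $\pp$ \emph{bad} if $\gcd(\pp)>N$, or if $0<\dist(lp/q,\Z^D)\le\rho$ for
some $0<l<q$. We count the bad residues $p$ modulo a fixed $q\asymp Q$.

The first kind accounts for a fraction at most
$\sum_{e>N}e^{-D}\le N^{1-D}$. For the second kind, fix $l$ and put
$e=\gcd(l,q)$. The residue of $lp$ must be a nonzero element of $e\Z^D$ of
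length at most $\rho q$. There are at most $(3\rho q/e)^D$ such elements, and
each comes from $e^D$ residues $p$. Altogether the bad fraction is at most
$CQ\rho^D$.

Let
\[
 \mathcal B_i=(\lfloor Qv^i\rfloor,Q)+\{0,\dots,R-1\}^{D+1}.
\]
The expected fraction of bad points in $\mathcal B_i$ is at most
$Ch^{-2}Q\rho^D$. Our third condition is that this fraction is at most
$N^{-6}$ for every $i$. It fails with probability at most
\[
 CN^6\sigma^{-1}h^{-2}Q\rho^D\le CQ^3\rho^D\le Ch^{D/3-6r},
\]
which tends to zero because $d\ge20r$.

\emph{Exponential sums.}
Fix a curve satisfying the three conditions. Let $\mathcal P_i$ consist of the
primitive points of $\mathcal B_i$ that are not bad. These points satisfy
\eqref{eq:noreturn}, and $|\mathcal P_i|\ge R^{D+1}/2$.

Let $\mathrm{mob}$ be the M\"obius function. Outside the bad set, the
indicator function of $\mathcal P_i$ equals
$\sum_{m\le N,\ m\mid\pp}\mathrm{mob}(m)$. On the bad set the two functions
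differ by at most $N+1$. For each $m$, the exponential sum over
$\mathcal B_i\cap m\Z^{D+1}$ is a product of $D+1$ geometric sums. By
\eqref{eq:nonres}, one of these is $O(1/\beta)$. The sum in \eqref{eq:weyl} is
therefore at most
\[
 CNR^D/\beta+CN^{-5}R^{D+1}\le CN^{-5}R^{D+1}.\qedhere
\]
\end{proof}

\section{Steering the actions and confining the normal modes}\label{sec:step}

Fix $\gamma_*$ as in Proposition~\ref{prop:periods}, and let $H_*$ and $P_*$
be the values of $H$ and $P$ on it. Put
\[
 \varsigma=\Lambda R/Q\le\kappa\varpi .
\]
An \emph{$i$-disc} is a family $\xi(v)\in\mathcal U$, indexed by the ball
$|v-v^i|\le\varsigma$, such that $\xi(v)$ has rotation vector $v$ and
\begin{gather}
 |y|\le w,\quad \|I-I^i\|\le\eta,\quad P=P_*,\quad
 |H-H_*|\le i\sigma\eta^2,\quad \|z\|_s^2\le i\sigma\eta^2,\label{eq:d1}\\
 \|\Delta\xi\|_1\le\Lambda\kappa^{-1}|\Delta v|,\qquad
 \|\Delta\cc\|\le\Lambda^2\eta|\Delta v|.\label{eq:d2}
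\end{gather}
We regard its points as endpoints of a pass. Since $(v,\cc)$ are coordinates,
an $i$-disc with $i\le1/\sigma$ satisfies $\|I-I^i\|\le C\eta^2$ and
$\|\Delta I\|\le C|\Delta v|$. Its diameter in $\hh^1$ is at most $\varpi$.

\begin{proposition}[One step]\label{prop:step}
Let $0\le i<1/\sigma$. For every $i$-disc there are $(p,q)\in\mathcal P_i$ and
an $(i+1)$-disc, each point of which is reached from the $i$-disc by $q-1$
quiet passes followed by one encounter.
\end{proposition}

The proof occupies the next three subsections. Let $\xi^*=\xi(v^i)$ be the
center of the given disc, with data $y^*,z^*,I^*,\cc^*$. We use this $I^*$ in
the definitions of $\MM$ and $G$. The first two subsections apply to every
$\pp\in\mathcal P_i$, and the third selects one of them.

\subsection{The flight}

Put $v_\pp=(p-y^*/2\pi)/q$. Let $B_\pp$ be the closed ball of radius $w/(10q)$
around $v_\pp$. It lies in the parameter domain of the disc, because
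$|v_\pp-v^i|\le CR/Q$. For $v\in B_\pp$, let $\xi_l$ be the starting point of
the $l$-th pass after $\xi=\xi(v)$.

The map $\RR_{2\pi l}$ is $Cl$-Lipschitz in $\hh^1$ on $\mathcal U$. As long
as the preceding passes are quiet, \eqref{eq:p0} therefore gives
$\xi_l\in\mathcal U$ and
\begin{equation}\label{eq:f0}
 \|\xi_l-\RR_{2\pi l}\xi\|_1\le C\nu Q^2,\qquad
 \|I_l-I\|+\bigl|\|z_l\|_s^2-\|z\|_s^2\bigr|\le C\nu Q .
\end{equation}
In particular $y_l=2\pi lp/q+O(w)$. By \eqref{eq:noreturn}, the point $\xi_l$
is then quiet if $l<q$. So \eqref{eq:f0} holds up to $l=q$.

Write $\xi^-=\xi_q$. Modulo $2\pi\Z^D$,
\begin{equation}\label{eq:f1}
 y^-=2\pi q(v-v_\pp)+O(\varpi).
\end{equation}
Thus $|y^-|\le2w/3$, and the $q$-th pass is an encounter. Since
$\|I^--I^*\|\le C\varsigma\le\varpi$, Lemma~\ref{lem:encounter} applies to it.

Now take two parameters in $B_\pp$, and assume inductively that
$\|\Delta\xi_l\|_1\le Q^2|\Delta v|$. By \eqref{eq:p2}--\eqref{eq:p4}, the
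quiet passes contribute at most $C\sqrt\nu\,Q^3|\Delta v|\le CQ^{-2}|\Delta v|$
in total to each of $\Delta y$, $\Delta I$, $\Delta\cc$ and $\|\Delta z\|_1$.
Each application of $\RR_{2\pi}$ adds $2\pi\Delta v+O(Q^{-2}|\Delta v|)$ to
$\Delta y$, and adds at most $C\eta|\Delta v|$ to $\|\Delta z\|_1$. Since
$\Lambda/\kappa\le\eta Q$, this closes the induction and gives
\begin{equation}\label{eq:f2}
 |\Delta y^--2\pi q\,\Delta v|+\|\Delta z^-\|_1\le C\eta Q|\Delta v|,\qquad
 \|\Delta I^-\|+\|\Delta\cc^-\|\le C|\Delta v| .
\end{equation}

\subsection{The new disc}

Let $\xi^+$ be the endpoint of the encounter. Note that $\mu\eta Q\ge1$ and
$\mu w=\kappa/\Lambda$. From \eqref{eq:f2}, \eqref{eq:e3} and
Lemma~\ref{lem:pass} we obtain
\begin{equation}\label{eq:n0}
\begin{gathered}
 \|\Delta\xi^+\|_1\le CQ|\Delta v|,\qquad
 \|\Delta\cc^+\|\le C\mu\eta Q|\Delta v|,\\
 \Delta I_\circ^+=-2\pi q\,\MM_{yy}(0,0)\Delta v+O(\kappa Q|\Delta v|/\Lambda).
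\end{gathered}
\end{equation}
Let $\mathsf B$ be the invertible matrix $\partial v/\partial I_\circ$, taken
at fixed $\cc$ and evaluated at $I^i$. Then
\[
 \Delta v^+=-2\pi q\,\mathsf B\MM_{yy}(0,0)\Delta v
 +O(\kappa Q|\Delta v|/\Lambda).
\]
By Lemma~\ref{lem:melnikov}, the linear part expands by at least $c\kappa Q$.
The Lipschitz inverse function theorem shows that
$|\Delta v^+|\ge c\kappa Q|\Delta v|$, and that the image of $B_\pp$ contains
the ball of radius $c\kappa w$ around $v^+(v_\pp)$.

At $v=v_\pp$ we have $y^-=O(\varpi)$. Since $\MM_y(0,0)=0$, estimates
\eqref{eq:e1} and \eqref{eq:p1} give $|v^+(v_\pp)-v^i|\le C\mu\eta$. Also
$|v^{i+1}-v^i|\le C\sigma\le C\kappa w/\Lambda$. Hence the image of $B_\pp$
contains the ball $|v^+-v^{i+1}|\le\varsigma$.

Restrict to the preimage of this ball, and use $v^+$ as the parameter. By
\eqref{eq:n0},
\[
 \|\Delta\xi^+\|_1\le C\kappa^{-1}|\Delta v^+|,\qquad
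 \|\Delta\cc^+\|\le C\Lambda\eta|\Delta v^+| ,
\]
so \eqref{eq:d2} holds. The first four conditions of \eqref{eq:d1} for $i+1$
follow from \eqref{eq:p0}, \eqref{eq:p1} and \eqref{eq:f0}. By \eqref{eq:f0},
the last one holds if
\begin{equation}\label{eq:goal}
 \|z^+\|_s^2-\|z^-\|_s^2\le\tfrac12\sigma\eta^2
\end{equation}
for all orbits ending on the new disc. It remains to find one
$\pp\in\mathcal P_i$ with this property.

\subsection{Selection of the period}

For each $\pp$, consider the orbit that ends at the center $v^+=v^{i+1}$ of
the new disc. Let $I$ be its action vector on the old disc, and define
\[
 \alpha_n=2\pi q\,\Omega_n(I),\qquad
 \zz=(e^{\ii\alpha_n}z_n^*)_{d<n\le N}.
\]
By \eqref{eq:f0}, we have $\|\Pi z^--\zz\|_1\le C\varpi$. The other orbits
ending on the new disc enter the encounter within $\hh^1$ distance $\varpi$ of
this one. Since $N^s\varpi=\eta^3$, estimate \eqref{eq:e2} gives, for all of
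these orbits,
\begin{equation}\label{eq:s0}
 \|z^+\|_s^2-\|z^-\|_s^2=G(y^-,\zz)+O(\mu\eta^2N^{-1/2}).
\end{equation}
Here and below $y^-$ refers to the central orbit.

\paragraph{The increment as a function of the phases.}
Regard $I_\circ$ as a function of $(v,\cc)$. By Lemma~\ref{lem:melnikov} there
is a point $y_0=O(\sigma/\kappa)$ with
\[
 -\MM_y(y_0,0)=I_\circ(v^{i+1},\cc^*)-I_\circ^* .
\]
It does not depend on $\pp$. Let $\MM^1$ and $\MM^2$ be the linear and
quadratic Taylor terms of $\MM$ in $z$, and put $\mathsf M=\MM_{yy}(y_0,0)$.
Evaluating at $(y_0,\zz)$, define
\[
 G_1=\mathcal D\MM^1=\operatorname{Re}\sum_{d<n\le N}g_ne^{\ii\alpha_n},\qquad
 G_2=\mathcal D\Bigl(\MM^2-\tfrac12\MM^1_y\cdot\mathsf M^{-1}\MM^1_y\Bigr).
\]
These are trigonometric polynomials in $\alpha$ whose coefficients do not
depend on $\pp$. The operator $\mathcal D$ differentiates in $\alpha$, so
$G_2$ has no constant term, and its frequencies lie in $\mathcal L$. The $C^3$
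bounds on $G$ and $\MM$ give $\sup_\alpha|G_2|\le C\Lambda\mu\eta^2$.

Put $\bar g=\max|g_n|$. We claim that
\begin{equation}\label{eq:s1}
 G(y^-,\zz)=G_1+G_2+O\bigl(\Lambda\eta N\bar g+\Lambda\mu\eta^2/N\bigr).
\end{equation}
Let $e=\|\cc^+-\cc^-\|$, so that $e\le C\mu\eta$. Since
$I_\circ^+=I_\circ(v^{i+1},\cc^+)$, estimate \eqref{eq:e1} gives
\begin{equation}\label{eq:s2}
 \MM_y(y^-,\zz)-\MM_y(y_0,0)=O(e+\mu\eta/N).
\end{equation}
Lemma~\ref{lem:melnikov} now yields
\begin{equation}\label{eq:s3}
 |y^--y_0|\le C\Lambda\eta .
\end{equation}
It follows that
\[
 \partial_{\theta_n}\MM(y^-,\zz)
 =\partial_{\theta_n}\MM^1(y_0,\zz)+O(\Lambda\mu\eta^2),
 \qquad n^3|\partial_{\theta_n}\MM^1(y_0,\zz)|\le|g_n| .
\]
So the normal part of \eqref{eq:e1} improves the bound on $e$ to
$e\le N\bar g+C\mu\eta/N$. Expanding \eqref{eq:s2} to first order, we obtain
\[
 y^--y_0=-\mathsf M^{-1}\MM^1_y(y_0,\zz)
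 +O\bigl(\kappa^{-1}N\bar g+\Lambda\eta/N\bigr).
\]
On the other hand, Taylor expansion of $G$ and \eqref{eq:s3} give
\[
 G(y^-,\zz)=\mathcal D\MM^1+\mathcal D\MM^2+\mathcal D\MM^1_y\cdot(y^--y_0)
 +O(\Lambda^2\mu\eta^3),
\]
with $|\mathcal D\MM^1_y|\le C\mu\eta$. Since $\mathsf M$ is symmetric, the
last two formulas prove \eqref{eq:s1}.

\paragraph{Equidistribution of the phases.}
Expand $\Omega_n$ at $(v^i,\cc^*)$. By \eqref{eq:d2} and
$Q\varsigma=\Lambda R$,
\[
 q\,\Omega_n(I)=\kk_n(I^*)\cdot(qv,q)+O(N^3\Lambda^3R\eta).
\]
By \eqref{eq:f1} and \eqref{eq:s3}, we have
$qv=p+(y_0-y^*)/2\pi+O(\Lambda\eta)$. Moreover
$\kk_n(I^*)-\kk_n(I^i)=O(N^3\eta^2)$, and $\mathcal P_i$ has diameter $O(R)$.
Therefore
\[
 \alpha_n=2\pi\,\kk_n(I^i)\cdot\pp+\alpha_n^0+O(N^{-6}),
\]
where $\alpha_n^0$ does not depend on $\pp$. Let $\mathbb E$ denote the average
over $\mathcal P_i$. By \eqref{eq:weyl},
\begin{equation}\label{eq:s4}
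 |\mathbb E\,e^{\ii\ell\cdot\alpha}|\le N^{-4}\qquad(\ell\in\mathcal L).
\end{equation}

\paragraph{A biased average.}
The plain average of $G_1$ is not small enough for \eqref{eq:goal}. We tilt
the average so that the linear term contributes with a negative sign. Choose
$m$ with $|g_m|=\bar g$, and put
\[
 \vartheta=1-\frac{\operatorname{Re}(g_me^{\ii\alpha_m})}{N\bar g},
\]
or $\vartheta=1$ if $\bar g=0$. Then $|\vartheta-1|\le1/N$, and \eqref{eq:s4}
gives
\[
 \mathbb E[\vartheta G_1]=-\frac{\bar g}{2N}+O(\bar gN^{-3}),\qquad
 |\mathbb E[\vartheta G_2]|\le\bigl(CN^{-2}+N^{-1}\bigr)\sup_\alpha|G_2| .
\]
Hence some $\pp\in\mathcal P_i$ satisfies
\[
 G_1+G_2\le-\frac{\bar g}{4N}+\frac{C\Lambda\mu\eta^2}{N}.
\]
The negative term absorbs the error $O(\Lambda\eta N\bar g)$ in \eqref{eq:s1}.
For this $\pp$, the right side of \eqref{eq:s0} is at most
$C\mu\eta^2N^{-1/2}\le C\sigma\eta^2/\Lambda$. This proves \eqref{eq:goal} and
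Proposition~\ref{prop:step}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

The points with $y=0$, $z=0$, $H=H_*$, $P=P_*$ and $|v-v^0|\le\varsigma$ near
$I^0$ form a $0$-disc. It consists of finite-gap states. Apply
Proposition~\ref{prop:step} successively $1/\sigma$ times, choose a point of
the last disc, and trace it back to the first.

This gives a solution of \eqref{eq:pde} with finite-gap initial datum. By
Lemma~\ref{lem:pass}, its values lie in $[-a_0+h,a+h^2]$. During the step that
starts from the $i$-disc, it satisfies $\|I-I^i\|+\|z\|_s\le C\eta$. Each step
has duration comparable to $Q$, so the total time is
\[
 T\le CQ/\sigma\le\kappa^{-2}h^{-r_0}.
\]
Let $\chi$ map this step affinely onto $[i\sigma,(i+1)\sigma]$. If $\delta'$
and $h$ are small, then $u(t)$ is within distance $\delta$ of
$\mathcal T_{\gamma(\chi(t))}$ in $H^s$.

It remains to check the third condition in the definition of shadowing. Given
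a ball in the torus of tangential angles, choose a real trigonometric
polynomial of mean one that is nonpositive outside the ball. Its degree $M_0$
depends only on the radius of the ball. During the first step,
$\dot\theta_S=\omega_S(\gamma_*(0))+O(\eta)$. By \eqref{eq:ends}, the average
of the polynomial along the solution over a time interval of length
$h^{-4}\ll Q$ is $1+O(h)$. So the angles enter the ball. The same argument
applies during the last step. Choosing the radius small in terms of $\delta$
completes the proof.\qed

\section{Examples of Hamiltonian perturbations}\label{sec:examples}

\subsection{Proof of Theorem~\ref{thm:examples}}

Take $a_0=1$ and $K_0(s)=40r_0$. In each case we verify
Assumption~\ref{ass:wall} with $\kappa=|f(a-h^2)|$. The last assertion of the
theorem then follows from (W1), since $h\to0$ in the stated limits.

\paragraph{Truncated powers.}
Let $f=\eps(u-1)_+^K$ and $a=1+h$. Then $\kappa=|\eps|(h-h^2)^K$. Conditions
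(W2) and (W3) are immediate, and the norm in (W1) is $O(\kappa h^{-k})$. Fix a
small $\alpha>0$, put $r=K+1+1/\alpha$, and choose
$h=\min(h_0,|\eps|^\alpha)$. Then $h^r\le\kappa\le h^{r_0}$, and
\[
 T\le C|\eps|^{-2-\alpha(2K+r_0)}.
\]
This proves (2).

\paragraph{Rational densities.}
Let $f=\eps(1-u)^{-K}$ and $a=1-h^{3/2}$. For small $\eps$, choose $h$ so that
\[
 \kappa=|\eps|(h^{3/2}+h^2)^{-K}=h^{r_0}.
\]
The norm in (W1) is $O(\kappa h^{-3k/2})$. The norm in (W2) is
$O(\kappa h^{K/2-k})$, which is $o(\kappa^{20})$ because $K\ge40r_0$.
Condition (W3) is clear. This proves (3).

\paragraph{Pure powers.}
Let $f=\pm u^K$, $h=K^{-2/3}$ and $\kappa=h^{r_0}$. Define $a$ by
$(a-h^2)^K=\kappa$. Then $1-a\asymp K^{-1}\log K$, so $0<1-a\le h$ for large
$K$. Since $Kh^2\to0$, the norm in (W1) is
$O(K^k\kappa)=O(\kappa h^{-3k/2})$. The norm in (W2) is at most
$K^k(1-h)^{K-k}$, which decays faster than every power of $K$. Condition (W3)
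is clear, and $T\le K^{2r_0}$. This proves (4).

\paragraph{A single smooth density.}
Choose a sequence $\gamma_1,\gamma_2,\dots$ of admissible curves of height one
that is uniformly dense among such curves for each index set $S_0$. Choose
$h_m\downarrow0$ so that Theorem~\ref{thm:main} applies for $h\le h_m$ to
$\gamma_1,\dots,\gamma_m$, with accuracy $1/m$ and $r=m^2$, for every $s$ with
$r_0(s)\le m$.

Take $\psi\in C^\infty(\R)$ with $\psi(t)=2t$ for $t\le0$, with
$0\le\psi''\le1$, and with bounded higher derivatives. We require $\psi'$ to
tend to infinity so slowly that $\psi'(t)\le m$ for $t\le\log(2/h_{m+1})$ and
$m\ge2$. Define $g=0$ on $(-\infty,1]$ and
\[
 g(1+x)=\exp\bigl(-\psi(\log(1/x))\bigr)\qquad(x>0).
\]
This function is smooth and nondecreasing. It is convex, because
$x^2g''=(\psi'^2-\psi'-\psi'')g$.

Since $\psi'\le2+|\log x|$, the derivatives of $g$ of order at most $k$ are
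$O(x^{-3k/2}g(1+x))$, and this majorant is increasing for small $x$. Also
$g(1+h+h^2)\le2g(1+h-h^2)$ for small $h$. Hence $f=\eps g$ satisfies
Assumption~\ref{ass:wall} with $a=1+h$, for all small $h$ and all
$0<|\eps|\le1$.

Fix $s$, $\gamma$ and $\delta$, and replace $\gamma$ by a nearby member of the
sequence. Let $m$ be large, let $h_{m+1}\le h\le h_m$, and let
$h^{m^2/2}\le|\eps|\le1$. Then
\[
 h^{m^2}\le|\eps|h^{2m}\le\kappa\le h^{r_0},
\]
so the curve is shadowed in time $T\le|\eps|^{-2}h^{-5m}$.

For $|\eps|$ bounded below, one fixed choice of $m$ and $h$ suffices. For small
$|\eps|$, note that the intervals $[h_{m+1}^{m^2/2},h_m^{m^2/8}]$ overlap and
cover all small positive numbers. We can therefore choose $m$ and $h$ with
$h^{m^2/2}\le|\eps|\le h^{m^2/8}$, and $m\to\infty$ as $\eps\to0$. Then
$T\le|\eps|^{-2-40/m}$. This proves (1).\qed

\subsection{Proof of Corollary~\ref{cor:trans}}

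(1) Let $I$ be regular with $A(I)=1$, and let $n$ be the index of a closed
gap. By \eqref{eq:height} and the implicit function theorem, there is a curve
$I(t)$, $0\le t\le t_*$, with $I(0)=I$ and $I_n(t)=t^2$, along which $H$, $P$
and $A$ are constant. Its restriction to $[t_1,t_*]$ is admissible for every
$t_1>0$. By Theorem~\ref{thm:examples}, there are solutions that start
arbitrarily close to $\mathcal T_I$ and reach $I_n\ge t_*^2/2$.

(2) By approximation, we may assume that $u_0$ and $u_1$ have actions in
$(0,\infty)^{S_0}$ for a common finite set $S_0$, with the same momentum $P_0$.
Let $I(t)$ be the segment joining their actions. If $c$ is small, then
$A(I(t))\le1/2$. We add high modes that raise the crest height to one and
make the energy constant.

Let $\mathbf e_n$ denote the coordinate vectors. For large $M$ and $L\gg M$,
consider
\[
 \widetilde I=\lambda I(t)+\sum_{M<n\le2M}\frac{\beta^2}{4j_nM^2}\,\mathbf e_n
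 +\frac{e}{j_L^3}\,\mathbf e_L .
\]
First take $e=0$. The added Birkhoff coordinates have $\hh^0$ norm
$O(M^{-1/2})$. By \eqref{eq:height}, as $M\to\infty$,
\[
 (P,A)(\widetilde I)\longrightarrow\bigl(\lambda P_0,\ A(\lambda I(t))+\beta\bigr)
\]
in $C^1$ with respect to $(t,\lambda,\beta)$. For large $M$ we can therefore
solve $P=P_0$ and $A=1$, with $\lambda$ near $1$ and $\beta$ near $1-A(I(t))$.

Fix such an $M$, and fix a number $E$ that exceeds $H$ on the resulting curve
by at least one. As $L\to\infty$, the last term of $\widetilde I$ changes
$(P,A,H)$ by $(0,0,e)+o(1)$, in $C^1$ on compact sets with $e>0$. The implicit
function theorem gives an admissible curve of height one with $H=E$. Its
endpoint tori pass arbitrarily close to $u_0$ and $u_1$ in $L^2$ when $M$ and
$L$ are large. Theorem~\ref{thm:examples} now gives the required
solution.\qed

\appendix
\section{Transversality of the normal frequencies}\label{sec:app}

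\begin{lemma}[Uniform transversality]\label{lem:trans}
There is $c>0$ with the following property. Let $\ww$ be a real sequence with
$\ww\cdot j=0$ whose normal part $\ell=(\ww_n)_{n>d}$ is an integer vector with
$1\le|\ell|_1\le2$. Then
\[
 |\ww\cdot\omega(I)|+|\nabla_{I_S}(\ww\cdot\omega)(I)|\ge c
 \qquad(I\in\mathscr N).
\]
\end{lemma}

\begin{proof}
Fix $I\in\mathscr N$. Put $Y^2=\prod_{m=0}^{2d}(\lambda-\lambda_m)$, and let
$t_n$, $n>d$, be the positions of the closed gaps. We use the following facts
from \cite[Section~A.1 and Proposition~A.4, with its proof]{Huang}.

There is a monic real polynomial $\mathsf P$ of degree $d$, with one zero $c_m$
in each open gap, such that
\[
 \mathsf a:=\mathsf P/Y=\lambda^{-1/2}+O(\lambda^{-5/2})\qquad(\lambda\to\infty).
\]
There are functions $q_n$, $n\ge1$, such that $Yq_1,\dots,Yq_d$ form a basis of
the real polynomials of degree less than $d$. For $n>d$, the function $Yq_n$ is
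real and rational. Its only finite pole is a simple pole at $t_n$, where $q_n$
has residue one. For all $n\ge1$,
\begin{gather}
 q_n=\tfrac12j_n\lambda^{-3/2}+\tfrac18\omega_n\lambda^{-5/2}
 +O(\lambda^{-7/2}),\label{eq:a1}\\
 \partial_{I_l}\partial_{I_n}V=\sum_{m=1}^d\beta_m\,q_l(c_m)\,q_n(c_m)
 \qquad(l\le d),\label{eq:a2}
\end{gather}
with constants $\beta_m$ that do not depend on $l$ or $n$.

For $n>d$ put
\[
 r_n(\lambda)=\frac{\mathsf a(\lambda)}{\mathsf a(t_n)(\lambda-t_n)} .
\]
Then $Y(r_n-q_n)$ is a real polynomial of degree less than $d$. Hence
$r_n=\sum_m\ww^n_mq_m$ for a vector $\ww^n\in\mathbf e_n+\R^S$. The function
$r_n$ vanishes at every $c_m$, so \eqref{eq:a2} gives
$(D^2V\,\ww^n)_l=0$ for $l\le d$. Comparing its expansion at infinity with
\eqref{eq:a1} gives the identities
\begin{equation}\label{eq:a3}
 \ww^n\cdot j=\frac2{\mathsf a(t_n)},\qquad
 \ww^n\cdot\omega=4t_n\,(\ww^n\cdot j).
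\end{equation}

The numbers $t_n$ are strictly increasing, and $t_n=\pi^2n^2+O(1)$ uniformly on
$\mathscr N$. Hence $|\ww^n\cdot j|\ge cn$, and $t_n-t_m\ge cn$ for $n>m>d$.
Put $\ww^\ell=\sum\ell_n\ww^n$. We claim that
\begin{equation}\label{eq:a4}
 |\ww^\ell\cdot j|+|\ww^\ell\cdot\omega|\ge c .
\end{equation}
This is clear if $\ell$ has one nonzero entry. If it has two, at $n>m$, then
\eqref{eq:a3} gives
\[
 |\ww^\ell\cdot\omega-4t_m\,\ww^\ell\cdot j|
 =4(t_n-t_m)\,|\ww^n\cdot j|\ge cn^2 .
\]
Since $|t_m|\le Cn^2$, this proves \eqref{eq:a4}.

Finally, write $\ww=\ww^\ell+e$ with $e\in\R^S$. At the point $I$ we have
$\nabla_{I_S}(\ww\cdot\omega)=-(D^2V)_{SS}\,e$, so (B3) gives
$|e|\le C|\nabla_{I_S}(\ww\cdot\omega)|$. Since $\ww\cdot j=0$, the left side
of \eqref{eq:a4} is at most $|\ww\cdot\omega|+C|e|$. The lemma follows.
\end{proof}

\end{document}
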